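# The arithmetic Bézout inequality without error term, and the Betke–Weil conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bost, Gillet and Soulé conjectured in 1994 that the error term in their arithmetic Bézout theorem can be taken to be zero:
$$h(X\cdot Y)\le h(X)\deg Y+h(Y)\deg X .$$
We prove this conjecture, give an exact formula for the difference of the two sides, and determine all cases of equality. We twist the equations of the diagonal by roots of unity and average the twists into a metric. We then show that the height varies monotonically on the way from the equations to their average. The same argument proves the reverse Alexandrov–Fenchel inequality conjectured by Betke and Weil, for all convex bodies and with its equality cases.

## 1. Introduction

### 1.1. The arithmetic Bézout inequality

Let $\mathbb K$ be a number field with ring of integers $\mathcal O$, and let $n\ge2$. Dimensions of cycles on $\mathbb P^{n-1}_{\mathcal O}$ are absolute dimensions. Thus a horizontal cycle $Z$ of dimension $r$ gives, for each embedding $\tau:\mathbb K\to\mathbb C$, an affine cone $Z_\tau\subset\mathbb C^n$ of dimension $r$.

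Write $\deg Z$ for the degree of the generic fibre of $Z$. Write $h_{\rm Fal}(Z)=\widehat{\deg}\big(\hat c_1(\overline{\mathcal O(1)})^r\mid Z\big)$ for its Faltings height with respect to the Fubini–Study metric. The projective height of Bost, Gillet and Soulé [BGS, §4.1] is
$$h(Z)=h_{\rm Fal}(Z)-[\mathbb K:\mathbb Q]\,\sigma_{r-1}\deg Z,\qquad \sigma_p=\tfrac12\sum_{j=1}^pH_j,\qquad H_j=\sum_{i=1}^j\frac1i .$$
Coordinate subspaces have height $0$. A subvariety of degree $e$ of the fibre over a prime $\mathfrak p$ has height $e\log\#\mathbb F_{\mathfrak p}$.

Let $X,Y$ be effective cycles of dimensions $a,b\ge1$, with $a+b\ge n$, whose generic fibres meet properly. The product $X\cdot Y$, which includes vertical components, is defined up to rational equivalence in the closed fibres, so it has a well-defined height. The arithmetic Bézout theorem, due to Bost–Gillet–Soulé and in a related form to Philippon [Ph2], states that
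$$h(X\cdot Y)\le h(X)\deg Y+h(Y)\deg X+C\,[\mathbb K:\mathbb Q]\deg X\deg Y .$$
The best general constant known to me is
$$C=\tfrac12(\operatorname{codim}X+\operatorname{codim}Y)\log2$$
from [BGS, Theorem 5.4.4]. Bost, Gillet and Soulé conjectured that one can take $C=0$ (see the introduction of [BGS]), and proved this when $X$ or $Y$ is a linear subspace. We prove it in general, with a remainder of the favourable sign.

For a smooth point $x$ of an $a$-dimensional cone $X\subset\mathbb C^n$, let $\Pi_x$ be the orthogonal projection onto the normal space $(T_xX)^\perp$. Put
$$\Pi(X)=\int_{\mathbb PX}\Pi_x\,\omega^{a-1},$$
where $\omega$ is the Fubini–Study form of mass one on a line. Extend this definition additively to cycles. For effective $X$, the Hermitian matrix $\Pi(X)$ is positive semidefinite.

**Theorem A.** *Let $X,Y$ be effective cycles on $\mathbb P^{n-1}_{\mathcal O}$ of dimensions $a,b\ge1$, with $a+b\ge n$, whose generic fibres meet properly. Then*
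$$h(X\cdot Y)\le h(X)\deg Y+h(Y)\deg X-\frac1{2\min(a,b)}\sum_{\tau}\operatorname{tr}\big(\Pi(X_\tau)\Pi(Y_\tau)\big).\tag{1}$$
*In particular,*
$$h(X\cdot Y)\le h(X)\deg Y+h(Y)\deg X.\tag{2}$$
*Equality holds in (2) if and only if, for every $\tau$, there is an orthogonal decomposition $\mathbb C^n=U\oplus U'$ such that $X_\tau$ is invariant under translation by $U$ and $Y_\tau$ is invariant under translation by $U'$.*

For example, equality holds when $X$ and $Y$ are defined by equations in disjoint sets of variables. So $C=0$ is optimal for all $n,a,b$. The exact defect in (2) is given by (8) and (12) below. Like the conjecture, the theorem concerns intersections that are proper on the generic fibre.

### 1.2. The reverse Alexandrov–Fenchel inequality

Let $V(\cdot,\dots,\cdot)$ denote mixed volume in $\mathbb R^n$ and $V_j$ the $j$-th intrinsic volume. Let $B^n$ be the unit ball and $\kappa_j$ the volume of $B^j$.

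**Theorem B.** *Let $K_1,\dots,K_m\subset\mathbb R^n$ be nonempty compact convex sets, $m\ge2$. Let $\alpha_1,\dots,\alpha_m$ be positive integers with sum $k\le n$. Then*
$$\frac1{\kappa_{n-k}}\binom{n}{\alpha_1,\dots,\alpha_m,n-k}V\big(K_1[\alpha_1],\dots,K_m[\alpha_m],B^n[n-k]\big)\le\prod_{i=1}^mV_{\alpha_i}(K_i).\tag{3}$$
*If $\dim K_i\ge\alpha_i$ for all $i$, equality holds if and only if the affine hulls of the $K_i$ are pairwise orthogonal.*

The case $k=n$, in which orthogonality forces $\dim K_i=\alpha_i$, is the conjecture of Betke and Weil [BW] as formulated by Böröczky and Hug [BH2, Conjecture 1.1]. It was known in the following cases:

- $n=2$ [BW];
- $m=2$ and $\alpha_1=1$ [BH1];
- all bodies but one are zonoids [BH2, Theorem 1.3];
- $\alpha_1=1$ and $K_3,\dots,K_m$ are zonoids [BH2, Theorem 1.5].

### 1.3. The method

Gualdi and Sombra [GS1] twist the equations of an intersection by torsion points and average the twists into a metric, the Ronkin metric. They identify the limit height of the twisted intersections with a height of the ambient variety for that metric. Their theorem and its generalizations [GS2, DHS] describe typical intersections, whereas Theorem A is about every intersection.

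A similar average appears for the equations $x=y$ on the product of cones $X\times Y$. The twist $(x,y)\mapsto(x,\zeta y)$ preserves $X\times Y$, so all the twisted intersections are copies of the given one. We use a quadratic mean in place of Ronkin's geometric mean. For every $d\ge 2$,
$$\frac1d\sum_{\zeta^d=1}|x-\zeta y|^2=|x|^2+|y|^2 .$$
For this averaged form, the height of $X\times Y$ is $h(X)\deg Y+h(Y)\deg X$. For the degenerate form $|x-y|^2$, its renormalized height is $h(X\cdot Y)$.

We join the two forms by a segment. The main new step is to express the derivative of the height of a variety as an average of the derivatives of the heights of its tangent spaces (Lemma 1). The tangent spaces of $X\times Y$ are themselves invariant under the twists, and this determines the sign of their contributions.

Sections 2–4 prove Theorem A. Section 5 proves Theorem B and is logically independent of them.

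## 2. Variation of the norm of a Chow form

Let $E$ be a finite-dimensional complex vector space. Let $Z$ be an effective cycle of algebraic cones in $E$, of dimension $r\ge1$ and degree $D$. Integrals over $Z$ are taken over the smooth loci of its components, with multiplicities.

A Chow form of $Z$ is a polynomial $F(u_1,\dots,u_r)$ in $r$ linear forms on $E$, determined up to a scalar. We use two classical properties.

- If $g\in\mathrm{GL}_r$ acts on the column $u=(u_1,\dots,u_r)^T$, then $F(gu)=(\det g)^DF(u)$.
- For generic $u_2,\dots,u_r$, the function $u_1\mapsto F(u)$ is a nonzero multiple of $\prod_{j=1}^Du_1(p_j)$. Here the vectors $p_j$ represent the points of $\mathbb PZ\cdot\{u_2=\dots=u_r=0\}$.

Let $Q$ be a positive definite Hermitian form on $E$, viewed as a squared norm. A *$Q$-Gaussian* is a random linear form $\sum g_iz_i$, where the $z_i$ are $Q$-orthonormal coordinates and the $g_i$ are independent standard complex Gaussians. Put $\delta_r=\mathbb E\log|\det\Gamma_r|$, where $\Gamma_r$ is a standard complex Gaussian $r\times r$ matrix, and put $\delta_0=0$. Define
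$$L_Q(F)=\mathbb E\log|F(u_1,\dots,u_r)|-D\delta_r ,$$
with $u_1,\dots,u_r$ independent $Q$-Gaussians. This is finite, because the logarithm of the modulus of a nonzero polynomial is integrable for Gaussian measure. We write $L$ when $Q$ is the standard form. For $r=0$, a Chow form is a nonzero constant and $L(F)=\log|F|$.

Let $\omega_Q$ be the Fubini–Study form of $Q$, and let $\mathrm{vol}_Q$ be the Riemannian volume induced by $Q$ on $Z$. Set
$$d\mu_Q=\pi^{-r}e^{-Q(z)}\,d\mathrm{vol}_Q(z).$$
For every bounded measurable function $\varphi$ on $\mathbb PZ$, polar coordinates give
$$\int_Z\varphi\,d\mu_Q=\int_{\mathbb PZ}\varphi\,\omega_Q^{r-1},\qquad\int_Z\varphi\,Q\,d\mu_Q=r\int_{\mathbb PZ}\varphi\,\omega_Q^{r-1}.\tag{4}$$
In particular, $\mu_Q(Z)=D$ for every $Q$.

**Lemma 1.** *Let $Q_t$ be a smooth family of positive definite Hermitian forms. For a smooth point $z$ of $Z$, let $\Delta_t(z)$ be the determinant of $Q_t|_{T_zZ}$ in a $Q_0$-orthonormal basis. Then*
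$$\frac d{dt}L_{Q_t}(F)=\frac12\int_Z\partial_t\log\Delta_t(z)\;d\mu_{Q_t}(z).$$

*Proof.* We first recover the usual change-of-metric formula (compare [Zh]). If $u_1$ is a $Q$-Gaussian, then $\mathbb E\log|u_1(p)|=\frac12\log Q(p)+\delta_1$. Hence, for fixed generic $u_2,\dots,u_r$, replacing $u_1$ by a $Q'$-Gaussian changes the expectation of $\log|F|$ by
$$\tfrac12\sum_j\log\big(Q'(p_j)/Q(p_j)\big).$$
Suppose that $u_2,\dots,u_r$ are independent Gaussians for forms $Q^{(2)},\dots,Q^{(r)}$. By Crofton's formula, the expected counting measure of the points $[p_j]$ is $\omega_{Q^{(2)}}\wedge\dots\wedge\omega_{Q^{(r)}}$ on $\mathbb PZ$. Since $|F|$ is symmetric in its arguments, we may replace them one at a time. This gives
$$L_{Q'}(F)-L_Q(F)=\frac12\sum_{j=0}^{r-1}\int_{\mathbb PZ}\log\frac{Q'}Q\;\omega_{Q'}^{j}\wedge\omega_Q^{r-1-j}.$$
Passing to the derivative and using (4), we get
$$\frac d{dt}L_{Q_t}(F)=\frac r2\int_{\mathbb PZ}\frac{\dot Q_t}{Q_t}\,\omega_{Q_t}^{r-1}=\frac12\int_Z\dot Q_t\,d\mu_{Q_t}.\tag{5}$$

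On the other hand, the total mass
$$D=\pi^{-r}\int_Ze^{-Q_t(z)}\Delta_t(z)\,d\mathrm{vol}_{Q_0}(z)$$
does not depend on $t$. We may differentiate under the integral sign. Indeed, locally in $t$, both $\Delta_t$ and $\partial_t\Delta_t$ are bounded by compactness of the Grassmannian, and a cone has polynomial volume growth. We obtain
$$\int_Z\dot Q_t\,d\mu_{Q_t}=\int_Z\partial_t\log\Delta_t\,d\mu_{Q_t}.$$
Substituting this in (5) proves the lemma. ∎

## 3. The Archimedean inequality

In this section $X,Y$ are effective cycles of cones in $\mathbb C^n$, of dimensions $a,b\ge1$. We assume that $c=a+b-n\ge0$ and that their supports meet in dimension $c$.

The cycle $J=X\times Y$ in $\mathbb C^n\oplus\mathbb C^n$ has dimension $r=n+c$ and degree $D=\deg X\deg Y$. Let $F$ be a Chow form of $J$, and put
$$R(u_1,\dots,u_c)=F\big(u_1(x),\dots,u_c(x),\,x_1-y_1,\dots,x_n-y_n\big).\tag{6}$$
By reduction to the diagonal [Fu, Example 8.4.5], $R$ is a Chow form of $X\cdot Y$. If $c=0$, it is a nonzero constant.

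For $0\le t<1$, consider the positive definite form
$$Q_t(x,y)=(1-t)(|x|^2+|y|^2)+t|x-y|^2=|x|^2+|y|^2-2t\operatorname{Re}\langle x,y\rangle ,$$
and set
$$f(t)=L_{Q_t}(F)-\frac{cD}2\log(1-t^2).$$
Then $f(0)=L(F)$.

**Lemma 2.** $\lim_{t\to1}f(t)=L(R)$.

*Proof.* Put $p=(x+y)/2$ and $q=x-y$. Then
$$Q_t=\alpha^2|p|^2+\beta^2|q|^2,\qquad\alpha=\sqrt{2(1-t)},\qquad\beta=\sqrt{(1+t)/2},$$
and $\alpha\beta=\sqrt{1-t^2}$. A column of $r$ independent $Q_t$-Gaussians can be written as $u=\alpha Ap+\beta Bq$, where $A,B$ are independent standard Gaussian $r\times n$ matrices.

By Gram–Schmidt, choose a unitary $r\times r$ matrix $g$, depending measurably on $B$ alone, such that $gB=\binom0{B'}$. Here $B'$ is an $n\times n$ matrix, invertible almost surely. Write $gA=\binom{A_1}{A_2}$, where $A_1$ has $c$ rows. By unitary invariance, $A_1$ and $A_2$ are standard Gaussian matrices, independent of each other and of $B$. With $\varepsilon=\alpha/\beta$, the equivariance of $F$ gives
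$$|F(u)|=\alpha^{cD}\beta^{nD}\,|\det B'|^D\;\big|F(A_1p,\;q+\varepsilon B'^{-1}A_2p)\big|.$$

The number $|\det B'|$ is the product of the Gram–Schmidt lengths of the columns of $B$. These lengths are distributed as the norms of standard Gaussian vectors in $\mathbb C^r,\mathbb C^{r-1},\dots,\mathbb C^{c+1}$. The same description of $|\det\Gamma_r|$ and $|\det\Gamma_c|$ shows that $\mathbb E\log|\det B'|=\delta_r-\delta_c$. Therefore the logarithm of the last factor above is integrable, and
$$f(t)=(n-c)D\log\beta+\Phi(\varepsilon)-D\delta_c,\qquad\Phi(\varepsilon)=\mathbb E\log\big|F(A_1p,\;q+\varepsilon B'^{-1}A_2p)\big|.$$

The law of $A_2$ is invariant under multiplication by $e^{i\theta}$. So $\Phi(\varepsilon)$ is the expectation of the mean of $\log|P|$ over the circle $|s|=\varepsilon$, where $P$ is the random polynomial
$$P(s)=F(A_1p,\;q+sB'^{-1}A_2p).$$
By Jensen's formula, this mean decreases to $\log|P(0)|$ as $\varepsilon\downarrow0$. Since $p=x-q/2$, row operations give $P(0)=F(A_1x,q)=R(A_1)$. Monotone convergence yields $\Phi(\varepsilon)\to\mathbb E\log|R(A_1)|$. As $t\to1$ we have $\varepsilon\to0$ and $\beta\to1$, and the lemma follows. ∎

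For smooth points $x\in X$ and $y\in Y$, let $C_{x,y}$ be the matrix of inner products between orthonormal bases of $(T_xX)^\perp$ and $(T_yY)^\perp$. Put $\ell=\min(n-a,n-b)$, and let $\lambda_1,\dots,\lambda_\ell$ be the squared singular values of $C_{x,y}$. Then
$$0\le\lambda_i\le1,\qquad\sum_i\lambda_i=\operatorname{tr}(\Pi_x\Pi_y),\qquad c+\ell=\min(a,b).\tag{7}$$

**Lemma 3.** $\Delta_t(x,y)=(1-t^2)^c\prod_{i=1}^\ell(1-t^2\lambda_i)$.

*Proof.* The matrix of $Q_t$ is $M_t=\begin{pmatrix}I&-tI\\-tI&I\end{pmatrix}$. It satisfies $\det M_t=(1-t^2)^n$ and $M_t^{-1}=(1-t^2)^{-1}M_{-t}$.

Let $T=T_xX\oplus T_yY$. Its orthogonal complement $(T_xX)^\perp\oplus(T_yY)^\perp$ has dimension $n-c$. Jacobi's identity for complementary principal minors gives
$$\det(M_t|_T)=\det M_t\cdot\det(M_t^{-1}|_{T^\perp})=(1-t^2)^c\det\begin{pmatrix}I&tC_{x,y}\\tC_{x,y}^*&I\end{pmatrix},$$
where the restrictions are restrictions of Hermitian forms. The last determinant equals $\det(I-t^2C_{x,y}^*C_{x,y})$. ∎

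Let $\mu_X,\mu_Y$ be the measures of Section 2 on $X,Y$ for the standard form.

**Proposition 4.** *We have*
$$L(F)-L(R)=\int_0^1\!\!\int_{X\times Y}\cosh\big(2t\operatorname{Re}\langle x,y\rangle\big)\;t(1-t^2)^c\sum_{i}\lambda_i\prod_{j\ne i}(1-t^2\lambda_j)\;d\mu_X\,d\mu_Y\,dt.\tag{8}$$
*Consequently,*
$$L(F)-L(R)\ge\frac{\operatorname{tr}\big(\Pi(X)\Pi(Y)\big)}{2\min(a,b)}\ge0.\tag{9}$$
*Moreover, $L(F)=L(R)$ if and only if there is an orthogonal decomposition $\mathbb C^n=U\oplus U'$ with $X+U=X$ and $Y+U'=Y$.*

*Proof.* By Lemmas 1 and 3, and because $\mu_{Q_t}(J)=D$,
$$f'(t)=-\int_J\sum_i\frac{t\lambda_i}{1-t^2\lambda_i}\,d\mu_{Q_t}.$$
By definition,
$$d\mu_{Q_t}=e^{2t\operatorname{Re}\langle x,y\rangle}\Delta_t(x,y)\,d\mu_X\,d\mu_Y .$$
The twist $y\mapsto-y$ preserves $\mu_Y$ and the $\lambda_i$, since $T_{-y}Y=T_yY$. Averaging over this twist replaces the exponential by the hyperbolic cosine. Integrating over $0\le t<1$ and applying Lemma 2 gives (8).

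By (7), the integrand in (8) is at least $t(1-t^2)^{\min(a,b)-1}\operatorname{tr}(\Pi_x\Pi_y)$. By (4), we have $\int_X\Pi_x\,d\mu_X=\Pi(X)$, and likewise for $Y$. Since $\int_0^1t(1-t^2)^{s-1}dt=1/(2s)$, we obtain (9).

Suppose that the decomposition exists. Then $(T_xX)^\perp\subset U'$ and $(T_yY)^\perp\subset U$. All the $\lambda_i$ vanish, and (8) gives $L(F)=L(R)$.

Conversely, suppose that $L(F)=L(R)$. By (9), the positive semidefinite matrices $\Pi(X)$ and $\Pi(Y)$ have orthogonal ranges. Put $U'=\ker\Pi(Y)$ and $U=U'^\perp$, so that $U\subset\ker\Pi(X)$. A vector $v\in\ker\Pi(X)$ is tangent to each component of $X$ at almost every smooth point, hence at every smooth point. Following the flow of this constant vector field, we get $x+sv\in X$ for smooth $x$ and small $s\in\mathbb C$. Since $X$ is closed and algebraic, this holds for all $x\in X$ and all $s$. Thus $X+U=X$, and in the same way $Y+U'=Y$. ∎

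## 4. Proof of Theorem A

For a polynomial $F$ over $\mathbb K$, let $\operatorname{ord}_{\mathfrak p}F$ be the least valuation of its coefficients. We use the following standard facts.

**(F1) Heights and Chow forms** ([Ph1], [So], [BGS, §4.3]). Let $Z$ be a horizontal effective cycle on $\mathbb P^M_{\mathcal O}$ of dimension $r$ and degree $D$, with Chow form $F$. Then
$$h_{\rm Fal}(Z)=\sum_\tau\Big(\int_{S^r}\log|F^\tau|+\frac{rD}2H_M\Big)-\sum_{\mathfrak p}\operatorname{ord}_{\mathfrak p}(F)\log\#\mathbb F_{\mathfrak p},$$
where $S$ is the unit sphere of $\mathbb C^{M+1}$ with its invariant probability measure.

**(F2) Chow forms and local intersection numbers** ([BGS, §4.3]). In the same setting, let $u_1,\dots,u_r$ be linear forms over $\mathcal O$ with no common zero on the generic fibre of $Z$. Then the part over $\mathfrak p$ of the zero-cycle class $\operatorname{div}u_1\cdots\operatorname{div}u_r\cdot Z$ has degree
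$$\operatorname{ord}_{\mathfrak p}\big(F(u_1,\dots,u_r)\big)-\operatorname{ord}_{\mathfrak p}F .$$

**(F3) Joins** ([BGS, §4.2]; see also [Ph2] and [Fu, Example 8.4.5 and §20.2]). Let $X,Y$ be horizontal. Their join $J\subset\mathbb P^{2n-1}_{\mathcal O}$, whose affine cone is the product of their affine cones, is horizontal and satisfies
$$h(J)=h(X)\deg Y+h(Y)\deg X .$$
The product of $J$ with the $n$ hyperplanes $x_i=y_i$ is the image of $X\cdot Y$ under the diagonal embedding, as a class supported on $X\cap Y$.

We first rewrite (F1). A standard Gaussian vector $g\in\mathbb C^j$ satisfies $\mathbb E\log|g|=\frac12(H_{j-1}-\gamma)$, where $\gamma$ is Euler's constant. Hence $\delta_r=\sigma_{r-1}-r\gamma/2$, and
$$L(F^\tau)=\int_{S^r}\log|F^\tau|+\frac{rD}2H_M-D\sigma_{r-1}.$$
So (F1) becomes
$$h(Z)=\sum_\tau L(F^\tau)-\sum_{\mathfrak p}\operatorname{ord}_{\mathfrak p}(F)\log\#\mathbb F_{\mathfrak p}.\tag{10}$$
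For $r=0$, $Z=0$ and $F\in\mathbb K^\times$, this identity is the product formula.

All terms of (1) are bilinear in $(X,Y)$. Suppose that $X$ lies in the fibre over $\mathfrak p$ and has degree $e$ there. Then $X\cdot Y$ is a class of degree $e\deg Y$ in that fibre, and (1) and (2) are equalities. We may therefore assume that $X$ and $Y$ are horizontal.

Let $F$ be a Chow form of $J$ over $\mathbb K$, and define $R$ by (6). Write
$$X\cdot Y=W+\sum_{\mathfrak p}W_{\mathfrak p},$$
with $W$ horizontal and $W_{\mathfrak p}$ in the fibre over $\mathfrak p$. Then $R$ is a Chow form of $W$.

Choose linear forms $u=(u_1,\dots,u_c)$ over $\mathcal O$ with $R(u)\ne0$. We compute the degree over $\mathfrak p$ of $\operatorname{div}u_1\cdots\operatorname{div}u_c\cdot(X\cdot Y)$ in two ways. By (F3), and (F2) for $J$, it equals
$$\operatorname{ord}_{\mathfrak p}(R(u))-\operatorname{ord}_{\mathfrak p}F .$$
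By (F2) for $W$, it equals
$$\operatorname{ord}_{\mathfrak p}(R(u))-\operatorname{ord}_{\mathfrak p}R+\deg_{\mathbb F_{\mathfrak p}}W_{\mathfrak p}.$$
Thus $\deg_{\mathbb F_{\mathfrak p}}W_{\mathfrak p}=\operatorname{ord}_{\mathfrak p}R-\operatorname{ord}_{\mathfrak p}F$. Adding the heights of the $W_{\mathfrak p}$ to formula (10) for $W$ gives
$$h(X\cdot Y)=\sum_\tau L(R^\tau)-\sum_{\mathfrak p}\operatorname{ord}_{\mathfrak p}(F)\log\#\mathbb F_{\mathfrak p}.\tag{11}$$

Subtract (11) from formula (10) for $J$ and use (F3). The finite places cancel, leaving
$$h(X)\deg Y+h(Y)\deg X-h(X\cdot Y)=\sum_\tau\big(L(F^\tau)-L(R^\tau)\big).\tag{12}$$
Proposition 4, applied for each $\tau$, proves all the assertions of Theorem A. ∎

## 5. Proof of Theorem B

Here the faces of a polytope play the role of the tangent spaces. General facts on convex bodies can be found in [Sch].

### 5.1. The variation formula

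We use the Wills functional and Hadwiger's formula [Ha]:
$$\mathcal W(K)=\sum_jV_j(K)=\int e^{-\pi\operatorname{dist}(z,K)^2}\,dz .$$
It is continuous in the Hausdorff metric, independent of the ambient Euclidean space, and multiplicative on orthogonal products. Since $\kappa_{n-k}V_k(K)=\binom nkV(K[k],B^n[n-k])$, the left side of (3) is the coefficient of $s^\alpha=\prod s_i^{\alpha_i}$ in the polynomial $\mathcal W(s_1K_1+\dots+s_mK_m)$.

Let $P\subset\mathbb R^d$ be a polytope and $Q$ a positive definite quadratic form. For a nonempty face $G$ of $P$, possibly $P$ itself, let $T_G$ be its direction space. Let $C_G$ be the cone of linear functionals that attain their maximum over $P$ at every point of $G$. This cone does not depend on $Q$. With $Q^*$ the dual form, put
$$\nu_Q(G)=\mathrm{vol}_Q(G)\int_{C_G}e^{-\pi Q^*}\,d\mathrm{vol}_{Q^*},\tag{13}$$
where the two volumes have dimensions $\dim G$ and $d-\dim G$. The integral is the external angle at $G$.

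The number $\nu_Q(G)$ is the contribution to Hadwiger's integral of those $z$ whose nearest point in $P$ lies in the relative interior of $G$. Thus $\mathcal W_Q(P)=\sum_G\nu_Q(G)$, and the $j$-dimensional faces contribute the $j$-th intrinsic volume. The analogue of Lemma 1 is the following identity of Schläfli type.

**Lemma 5.** *Let $Q_t$ be a smooth family of positive definite quadratic forms, and let $\Delta_t(G)$ be the determinant of $Q_t|_{T_G}$ in a fixed basis. Then*
$$\frac d{dt}\mathcal W_{Q_t}(P)=\frac12\sum_G\nu_{Q_t}(G)\,\partial_t\log\Delta_t(G).$$

*Proof.* Fix $t$, choose $Q_t$-orthonormal coordinates, and let $S$ be the matrix of $\dot Q_t$. Let $v(z)$ be $z$ minus its nearest point in $P$. Since the nearest point is unique, the $t$-derivative of the squared distance is $\langle Sv,v\rangle$. Differentiation under the integral sign, justified by Gaussian decay, gives
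$$\frac d{dt}\mathcal W_{Q_t}(P)=\int\Big(\tfrac12\operatorname{tr}S-\pi\langle Sv,v\rangle\Big)e^{-\pi|v|^2}dz .$$

Let $p_G$ be the orthogonal projection onto $T_G$. In the interior of the region belonging to $G$, the map $v$ is affine with derivative $I-p_G$, and $\nabla|v|^2=2v$. In that region,
$$\operatorname{div}\big(e^{-\pi|v|^2}Sv\big)=\Big(\operatorname{tr}\big(S(I-p_G)\big)-2\pi\langle Sv,v\rangle\Big)e^{-\pi|v|^2}.$$
The vector field $e^{-\pi|v|^2}Sv$ is Lipschitz and rapidly decreasing, so its divergence has integral zero. Subtracting half of this integral from the previous formula leaves $\frac12\sum_G\nu_{Q_t}(G)\operatorname{tr}(Sp_G)$. Finally, $\operatorname{tr}(Sp_G)=\partial_t\log\Delta_t(G)$. ∎

### 5.2. The inequality

Suppose first that the $K_i$ are polytopes. On $(\mathbb R^n)^m$, put
$$Q_t(x)=(1-t)\sum_i|x_i|^2+t\,\Big|\sum_ix_i\Big|^2,\qquad0\le t<1 .$$
As before, $Q_0$ is the average of the torsion twists $|\pm x_1\pm\dots\pm x_m|^2$ of the degenerate form $Q_1$.

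The faces of $K_1\times\dots\times K_m$ are the products $G=G_1\times\dots\times G_m$ of faces. Let $\mathcal G$ be the set of those with $\dim G_i=\alpha_i$ for all $i$, and put
$$w(t)=\sum_{G\in\mathcal G}\nu_{Q_t}(G).$$
For $s_i>0$, let $P(s)=s_1K_1\times\dots\times s_mK_m$. This scaling leaves $T_G$ and $C_G$ unchanged and multiplies $\nu_{Q_t}(G)$ by $\prod s_i^{\dim G_i}$. So $w(t)$ is the coefficient of $s^\alpha$ in $\mathcal W_{Q_t}(P(s))$. In particular,
$$w(0)=\prod_iV_{\alpha_i}(K_i).$$

The map $x\mapsto(\sqrt{1-t}\,x,\ \sqrt t\sum_i x_i)$ embeds $(\mathbb R^{nm},Q_t)$ isometrically in $\mathbb R^{nm+n}$. As $t\to1$, the image of $P(s)$ tends to $\{0\}\times\sum_i s_iK_i$. By continuity of $\mathcal W$, the limit $w(1):=\lim_{t\to1}w(t)$ is the left side of (3).

Let $G\in\mathcal G$, and choose an orthonormal basis of each $T_{G_i}$. The matrix of $Q_t|_{T_G}$ is then $I+tS_G$, where $S_G$ is symmetric with zero diagonal blocks. Since $0\le Q_1\le mQ_0$, the eigenvalues $\theta_1,\dots,\theta_k$ of $S_G$ satisfy
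$$-1\le\theta_l\le m-1,\qquad\sum_l\theta_l=0,\qquad\sum_l\theta_l^2=\sum_{i\ne j}\operatorname{tr}(p_{G_i}p_{G_j}).$$
Consequently,
$$\partial_t\log\Delta_t(G)=\sum_l\frac{\theta_l}{1+t\theta_l}=-t\sum_l\frac{\theta_l^2}{1+t\theta_l}\le-\frac tm\sum_l\theta_l^2 .$$
Apply Lemma 5 to $P(s)$ and compare coefficients of $s^\alpha$. We get
$$w'(t)\le-\frac t{2m}\sum_{G\in\mathcal G}\nu_{Q_t}(G)\sum_{i\ne j}\operatorname{tr}(p_{G_i}p_{G_j})\le0 .\tag{14}$$
Thus $w(1)\le w(0)$. This is (3) for polytopes, and the general case follows by approximation.

### 5.3. The equality cases

If the affine hulls are pairwise orthogonal, then $\sum_i s_iK_i$ is congruent to $s_1K_1\times\dots\times s_mK_m$, and equality holds.

For the converse, we prove two estimates for polytopes that survive approximation. Define positive semidefinite matrices
$$M_i=\sum_{\dim G_i=\alpha_i}\nu(G_i)\,p_{G_i},$$
where $G_i$ runs over faces of $K_i$ and $\nu$ refers to the standard form on $\mathbb R^n$. Then $\operatorname{tr}M_i=\alpha_iV_{\alpha_i}(K_i)$.

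For $0\le t\le\frac12$ we have $\frac12Q_0\le Q_t\le mQ_0$, and hence $\frac1mQ_0^*\le Q_t^*\le2Q_0^*$. By (13), for $G\in\mathcal G$,
$$\nu_{Q_t}(G)\ge2^{-k/2}(2m)^{-(nm-k)/2}\,\nu_{Q_0}(G)\ge(2m)^{-nm/2}\prod_i\nu(G_i).$$
Integrate (14) over $[0,\frac12]$ and use $w(1)\le w(\frac12)$. With $\eta=\frac18(2m)^{-1-nm/2}$, we obtain the first estimate:
$$w(0)-w(1)\ge\eta\sum_{i\ne j}\operatorname{tr}(M_iM_j)\prod_{l\ne i,j}V_{\alpha_l}(K_l).\tag{15}$$

Next let $e$ be a unit vector. Let $\phi(s)$ be the $\alpha_i$-th intrinsic volume of the image of $K_i$ under $x\mapsto x+(s-1)\langle x,e\rangle e$. These images form a shadow system, and intrinsic volumes are convex along shadow systems ([Sh]; [Sch, §10.4]). So $\phi$ is convex.

Apply Lemma 5 to the dilates of $K_i$ and the forms $|x|^2+(s^2-1)\langle x,e\rangle^2$. The part homogeneous of degree $\alpha_i$ gives $\phi'(1)=\langle M_ie,e\rangle$. Convexity then gives the second estimate:
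$$\langle M_ie,e\rangle\ge\phi(1)-\phi(0)=V_{\alpha_i}(K_i)-V_{\alpha_i}(K_i|e^\perp),\tag{16}$$
where $K_i|e^\perp$ is the orthogonal projection of $K_i$ onto $e^\perp$.

Now let the $K_i$ be arbitrary compact convex sets with $\dim K_i\ge\alpha_i$, and approximate them by polytopes. The matrices $M_i$ of the approximants have bounded traces, so they converge along a subsequence. Call the limits $M_i$ again. By continuity, (15) and (16) remain true, with $w(0)$ and $w(1)$ standing for the right and left sides of (3).

Suppose that equality holds in (3). All the $V_{\alpha_l}(K_l)$ are positive, so (15) gives $\operatorname{tr}(M_iM_j)=0$ for $i\ne j$. Hence the ranges of the $M_i$ are pairwise orthogonal.

We use [BH2, Lemma 3.1]: if $1\le j\le n-1$ and $\dim K\ge j$, then $V_j(K|e^\perp)\le V_j(K)$, with equality only if $K$ lies in a translate of $e^\perp$. Here $\alpha_i\le n-1$ because $m\ge2$. By (16), $K_i$ therefore lies in a translate of $e^\perp$ for every unit vector $e\in\ker M_i$. So $K_i$ lies in a translate of the range of $M_i$, and the affine hulls of the $K_i$ are pairwise orthogonal. ∎
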